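# Néron's height inequality for nef divisors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a projective variety of dimension $d$ over $\overline{\mathbb Q}$ and $h\ge 1$ an ample height on $X$. Néron proved that the height of a numerically trivial divisor is $O(h^{1/2})$. We show that every nef $\mathbb R$-divisor $D$ of numerical dimension $\nu$ satisfies
$$h_D(x)\ \ge\ -C\,h(x)^{(\nu+1)/(\nu+2)}\qquad\text{for all }x\in X(\overline{\mathbb Q}).$$
For an arbitrary divisor, the inequality holds with exponent $d/(d+1)$ outside the restricted base locus. It follows that the nef canonical height attached to the first dynamical degree of an endomorphism is non-negative.

**Table of Contents**

Introduction
1. Review of heights and intersection numbers
2. Vanishing theorem for small numerical dimension
3. Sections with small values over torsion points
4. Heights outside the base locus
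5. Proof of the main theorem
6. Canonical heights and the cone of curves

References

## Introduction

Let $X$ be a projective variety over $\overline{\mathbb Q}$, and let $h\geq 1$ be a Weil height attached to an ample divisor. If a divisor $D$ is numerically trivial, then
$$|h_D(x)|\le C\sqrt{h(x)}\qquad (x\in X(\overline{\mathbb Q})).$$
This is Néron's inequality (cf. [Ne], [HS, §B.5]). Its usual proof rests on the Néron–Tate pairing of the Albanese variety.

If $D$ is only nef, then adding a small ample divisor gives
$$h_D(x)\ge-\varepsilon h(x)-C_\varepsilon \tag{0.1}$$
for every $\varepsilon>0$, with no information on $C_\varepsilon$. Néron's inequality improves (0.1) when $D$ is numerically equivalent to a semiample divisor. But a nef class need not contain any effective $\mathbb R$-divisor, as Mumford's example shows [Lz, Example 1.5.2]. For a general nef divisor, (0.1) is the best lower bound that we know of in the literature. The recent work of Zhang [Zh] on heights of nef line bundles goes in the other direction, bounding arithmetic self-intersections from above.

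The problem treated here is whether the power saving in Néron's inequality extends to all nef divisors. We show that it does.

For a nef $\mathbb R$-divisor $D$, the *numerical dimension* $\nu(D)$ is the largest $k$ such that $(D^k\cdot V)>0$ for some subvariety $V$ of dimension $k$. For any $\mathbb R$-divisor $D$, the *restricted base locus* [ELMNP] is
$$\mathbf B_-(D)=\bigcup_A\mathbf B(D+A).$$
Here $\mathbf B$ is the stable base locus, and $A$ runs over the ample $\mathbb R$-divisors for which $D+A$ is a $\mathbb Q$-divisor. This locus is empty exactly when $D$ is nef. For a pseudo-effective $D$ it can be Zariski dense [Le].

**Main Theorem.** *Let $X$ be a projective variety of dimension $d\ge1$ over $\overline{\mathbb Q}$, and let $D_1,\dots,D_r$ be Cartier divisors with Weil heights $h_{D_1},\dots,h_{D_r}$. There is a constant $C$ with the following property. For $t\in\mathbb R^r$, put $D=\sum t_iD_i$, $h_D=\sum t_ih_{D_i}$ and $|t|=\max|t_i|$.*

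1. *If $D$ is nef and $\nu=\nu(D)$, then*
$$h_D(x)\ge -C|t|\,h(x)^{(\nu+1)/(\nu+2)}\qquad\text{for all }x\in X(\overline{\mathbb Q}).$$
2. *For arbitrary $D$,*
$$h_D(x)\ge -C|t|\,h(x)^{d/(d+1)}\qquad\text{for all }x\in X(\overline{\mathbb Q})\setminus\mathbf B_-(D).$$

There is no restriction on the degree of $x$. For $\nu=0$, part (1) applied to $\pm D$ is Néron's inequality, which is thus obtained without abelian varieties. The proof has four steps.

**Step 1.** We approximate $mD$ by an integral divisor $L_m$ such that $L_m-mD$ stays bounded and $L_m$ has no base point outside $\mathbf B_-(D)$. A lower bound $h_{L_m}\ge-Cm^{e+1}$ at these points then gives the theorem with exponent $e/(e+1)$.

**Step 2.** When $D$ is nef, the sections of $L_m$ can be computed on complete intersections of dimension $e=\nu+1$ whose degree is independent of $m$. This follows from the next theorem. We deduce it from Bogomolov's inequality by adapting Mumford's proof of Ramanujam's vanishing theorem (cf. [Re]).

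**Theorem A** (cf. Theorem 2.1). *Let $Y$ be a smooth projective variety, $P$ a nef $\mathbb R$-divisor, and $M$ an integral divisor such that $M+P$ is ample. Then $H^i(Y,\mathcal O(-M))=0$ for $i\in\{0,1\}$ with $i<\dim Y-\nu(P)$.*

**Step 3.** On such a complete intersection, a section solves a linear system of rank $O(m^e)$ whose equations have height $O(m)$. The equations are of the kind used by Bombieri [Bm]. Moving the complete intersection, we bound the values of one fixed section of $L_m$ on a Zariski dense subset of $X$. Equidistribution of roots of unity turns this into a bound for the section itself. The case $e=d$ needs no hypothesis on the divisor and reads as follows.

**Theorem B** (cf. Theorem 4.1). *Assume that $X$ is smooth. For $n\in\mathbb Z^r$ and $L=\sum n_iD_i$, one has $h_L\ge-C|n|^{d+1}$ outside the base locus of $|L|$, where $C$ does not depend on $n$.*

**Step 4.** We choose $m$ according to the height of $x$.

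In §6 we give two consequences. One is the following.

**Corollary C** (cf. Corollary 6.1). *Let $f$ be a surjective endomorphism of a smooth projective variety with first dynamical degree $\delta>1$, and let $D$ be nef with $f^*D\equiv\delta D$. Then the canonical height $\hat h_{D,f}$ of Kawaguchi and Silverman is non-negative.*

For no $\nu$ can the exponent in (1) be replaced by a number less than $1/2$ (Example 6.3). We have not determined the best exponent when $\nu\ge1$.

**Question D.** Does $h_D\ge-C\sqrt h$ hold for every nef divisor $D$?

## 1. Review of heights and intersection numbers

Varieties are integral and defined over $\overline{\mathbb Q}$, and points are $\overline{\mathbb Q}$-points. Divisors are Cartier, and $\mathbb R$-divisors are real combinations of Cartier divisors.

**1.1 Heights.** For a place $v$ of a number field $F$, put $n_v=[F_v:\mathbb Q_v]/[F:\mathbb Q]$, and let $|\cdot|_v$ extend the usual absolute value on $\mathbb Q_v$. We write
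$$\operatorname{ht}(a_0:\dots:a_k)=\sum_v n_v\log\max_i|a_i|_v,\qquad \operatorname{ht}(a)=\operatorname{ht}(1:a).$$
We use the standard properties of Weil heights [BG], [HS]. In particular, every Weil height on $X$ is $O(h)$.

**Lemma 1.2.** *Consider a solvable linear system $\sum_k a_{ik}u_k=b_i$ over $\overline{\mathbb Q}$, with finitely many unknowns and possibly infinitely many equations. Suppose that $(a_{ik})$ has rank $R\ge1$ and that each non-zero row $(a_{i1}:a_{i2}:\dots:b_i)$ has height at most $B$. Then some solution satisfies $\operatorname{ht}(1:u)\le R(B+\log R)$.*

*Proof.* Choose a non-zero $R\times R$ minor. The corresponding $R$ equations imply the others. Set the unknowns outside this minor equal to zero. By Cramer's rule, the remaining coordinates of $(1:u)$ are, up to sign and a common factor, maximal minors of the $R$ augmented rows. At a finite place, such a minor is bounded by the product of the maximum norms of the rows. At an infinite place there is a further factor $R!$. ∎

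**Lemma 1.3.** *Let $g:X'\to X$ be a surjective morphism of projective varieties, with ample heights $h'\ge1$ and $h\ge1$. There is a constant $C$ such that every $x\in X$ has a preimage $x'$ with $h'(x')\le Ch(x)$.*

*Proof.* Let $W\subset X$ be a subvariety, and choose a subvariety $W'\subset X'$ which is generically finite onto $W$. The pull-back of an ample divisor to $W'$ is big. By Kodaira's lemma, $h'\le C_W\,h\circ g$ on a dense open subset of $W'$. The image of this subset contains a dense open subset of $W$. We conclude by Noetherian induction. ∎

**1.4 Hodge index theorem.** Let $Y$ be smooth and projective of dimension $n\ge2$, and let $\Theta$ be a product of $n-2$ nef $\mathbb R$-divisors. The form $q(\alpha,\beta)=\alpha\cdot\beta\cdot\Theta$ on $N^1(Y)_{\mathbb R}$ has at most one positive eigenvalue. For ample $\mathbb Q$-divisors this follows by restriction to a surface, and the general case is a limit of these. Hence, if $q(\alpha,\alpha)>0$, then
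$$q(\alpha,\alpha)\,q(\beta,\beta)\le q(\alpha,\beta)^2\quad\text{for all }\beta, \tag{1.4.1}$$
$$q(\alpha,\beta)=0\ \text{ and }\ q(\beta,\beta)\ge0\ \Longrightarrow\ q(\beta,\cdot)=0. \tag{1.4.2}$$
Both hold because $q$ is negative semidefinite on $\alpha^\perp$.

**1.5 Bogomolov's inequality.** Let $N_1,\dots,N_{n-2},A$ be ample $\mathbb Q$-divisors on $Y$, and put $\Theta=N_1\cdots N_{n-2}$. If a vector bundle $E$ of rank two is slope semistable with respect to the curve class $A\cdot\Theta$, then
$$(4c_2(E)-c_1(E)^2)\cdot\Theta\ge0.$$
See [Bg], and [Mi, §4] for this form with several polarizations.

**1.6 Global generation.** Let $X$ be smooth and projective of dimension $d$, let $A$ be very ample, and let $M$ be an integral divisor. Then
$$x\notin\mathbf B(M)\ \Longrightarrow\ x\notin\operatorname{Bs}|K_X+(d+1)A+M|. \tag{1.6.1}$$
Indeed, choose an effective $\Delta\sim_{\mathbb Q}M$ whose support avoids $x$. By Nadel vanishing and Castelnuovo–Mumford regularity, the sheaf $\mathcal O(K_X+(d+1)A+M)\otimes\mathcal J(\Delta)$ is globally generated [Lz, §9.4]. The multiplier ideal $\mathcal J(\Delta)$ is trivial at $x$.

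## 2. Vanishing theorem for small numerical dimension

In the following theorem the divisor $P$ may be arbitrarily large. This is what makes Step 2 uniform in $m$.

**Theorem 2.1.** *Let $Y$ be a smooth projective variety of dimension $n$, $P$ a nef $\mathbb R$-divisor, and $M$ an integral divisor such that $M+P$ is ample.*

1. *If $\nu(P)\le n-1$, then $H^0(Y,\mathcal O(-M))=0$.*
2. *If $\nu(P)\le n-2$, then $H^1(Y,\mathcal O(-M))=0$.*

*Proof.* Put $A=M+P$, and let $k$ be the largest integer with $P^kA^{n-k}>0$. Then $k\le\nu(P)$. For any nef class $N$, the class $cA-N$ is ample for large $c$. This has two consequences. First, $P^jA^{n-j}>0$ for all $j\le k$. Second, the product of $P^{k+1}$ with any $n-k-1$ nef classes is zero, and by linearity so is its product with any $n-k-1$ divisor classes.

(1) We have $(-M)\cdot P^kA^{n-k-1}=-P^kA^{n-k}<0$. Hence $-M$ is not effective.

(2) Put $\Omega=P^kA^{n-k-2}$ and $w=A^2\Omega>0$. Then
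$$M\cdot\beta\cdot\Omega=A\cdot\beta\cdot\Omega\quad\text{for every divisor class }\beta. \tag{2.1.1}$$
Consider $(n-1)$-tuples $(N_1,\dots,N_{n-2},A')$ of nef classes, and write $\Theta=N_1\cdots N_{n-2}$. One of them is $(P,\dots,P,A,\dots,A)$, with $k$ entries equal to $P$. By (2.1.1), it has a convex neighborhood $\mathcal U$, in the set of nef tuples, on which
$$M^2\Theta>0,\qquad M\cdot A'\cdot\Theta>0,\qquad A'^2\Theta>0.$$

Suppose that $H^1(Y,\mathcal O(-M))\ne0$, and take a non-split extension
$$0\to\mathcal O_Y\to E\to\mathcal O_Y(M)\to0.$$
Here $c_1(E)=M$ and $c_2(E)=0$. Choose a tuple of ample rational classes in $\mathcal U$. By 1.5, $E$ is unstable for this tuple. So there is a saturated invertible subsheaf $\mathcal O(N)\subset E$ with $(2N-M)\cdot A'\cdot\Theta>0$.

In particular $N\cdot A'\cdot\Theta>0$, so $\mathcal O(N)$ is not contained in $\mathcal O_Y$. Thus $N\sim M-B$ with $B$ effective, and $B\ne0$ because the extension does not split. The section of $E(-N)$ defined by the inclusion vanishes in codimension at least two. Therefore $c_2(E(-N))=-(M-B)\cdot B$ is represented by an effective cycle, and
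$$(M-B)\cdot B\cdot\Theta'\le0\quad\text{for every product $\Theta'$ of $n-2$ nef classes.} \tag{2.1.2}$$

**Claim 2.1.3.** $A\cdot B\cdot\Omega=0$.

By (2.1.2), every tuple in $\mathcal U$ satisfies
$$(M-2B)^2\Theta=M^2\Theta-4(M-B)\cdot B\cdot\Theta>0.$$
So (1.4.1) shows that $(M-2B)\cdot A'\cdot\Theta$ never vanishes on $\mathcal U$. It is positive at the chosen rational tuple, hence on all of $\mathcal U$. Put $u=A\cdot B\cdot\Omega\ge0$. At the central tuple we obtain $w-2u>0$. On the other hand, (2.1.1), (2.1.2) and (1.4.1) give
$$u\le B^2\Omega\le u^2/w.$$
Since $u<w$, this forces $u=0$, and the claim follows.

Let $j$ be the largest integer with $P^jA^{n-1-j}\cdot B>0$. It exists because $B\ne0$. Positivity for one exponent implies positivity for all smaller ones, so the claim gives $j<k$. Put $\Omega'=P^jA^{n-2-j}$. Then $B\cdot P\cdot\Omega'=0$, and (2.1.2) gives
$$B^2\Omega'\ge M\cdot B\cdot\Omega'=A\cdot B\cdot\Omega'>0.$$
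As $P^2\Omega'\ge0$, we may apply (1.4.2) with $\alpha=B$ and $\beta=P$. It gives $P^{j+1}A^{n-1-j}=0$. This contradicts $j+1\le k$. ∎

## 3. Sections with small values over torsion points

We begin with polynomials. For a polynomial $a$ over a number field, let $|a|_v$ be the maximum of the absolute values of its coefficients, and put $\operatorname{ht}^+(a)=\sum_vn_v\log^+|a|_v$.

**Lemma 3.1.** *Let $a\in\overline{\mathbb Q}[T_1,\dots,T_d]$ have degree at most $N$, and let $U\subset\mathbb G_m^d$ be a non-empty Zariski open set. If $\operatorname{ht}(a(\zeta))\le B$ for all torsion points $\zeta\in U$, then*
$$\operatorname{ht}^+(a)\le B+dN\log2.$$

*Proof.* We may assume $a\ne0$. Let $F$ be a number field containing its coefficients, and let $\Sigma$ be the finite set of finite places with $|a|_v>1$. For $v\in\Sigma$, divide $a$ by a coefficient of largest absolute value, and call the reduction $\bar a_v$. It is a non-zero polynomial. Let $g$ be a non-zero polynomial vanishing on $\mathbb G_m^d\setminus U$.

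There are primes $p_1<\dots<p_d$, with $p_1$ as large as we wish, having the following property. Neither $g$ nor any $\bar a_v$ vanishes at a point, over the algebraic closure of its coefficient field, whose $j$-th coordinate has order exactly $p_j$ for every $j$. Indeed, a non-zero polynomial becomes identically zero for only finitely many values of its first variable. So it suffices to take $p_1$ large, and then to repeat the argument for the finitely many resulting specializations. We also take the $p_j$ unramified in $F$ and prime to $\Sigma$.

Let $\zeta\in\mathbb G_m^d(\overline{\mathbb Q})$ have coordinates of orders $p_1,\dots,p_d$. Then $\zeta\in U$, and $|a(\zeta)|_w=|a|_v$ for all $w\mid v\in\Sigma$. The fields $F$ and $\mathbb Q(\zeta)$ are linearly disjoint, so the conjugates of $\zeta$ over $F$ are all the points with these orders. As $p_1\to\infty$, they equidistribute on the compact torus $(S^1)^d$. Since $\log^+|a(\cdot)|_v$ is continuous there, we get
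$$B\ge\sum_{v\nmid\infty}n_v\log^+|a|_v+\sum_{v\mid\infty}n_v\int_{(S^1)^d}\log^+|a(T)|_v\,d\mu(T),$$
where $\mu$ is the Haar probability measure. Mahler's inequality [BG, §1.6] says that
$$\int\log|a(T)|_v\,d\mu\ge\log|a|_v-dN\log2.$$
So each integral in the preceding sum is at least $\log^+|a|_v-dN\log2$. ∎

**3.2 Notation.** In the rest of §3 and in §4, $X$ is smooth and projective of dimension $d$, and $H$ is very ample. We fix a basis $z_0,\dots,z_b$ of $H^0(X,H)$ such that $z_0,\dots,z_d$ have no common zero. Thus $X\subset\mathbb P^b$, and
$$\pi=(z_0:\dots:z_d):X\to\mathbb P^d$$
is finite and flat. Let $\ell$ be its degree.

**Proposition 3.3.** *Let $N\ge1$ and $f_1,\dots,f_k\in H^0(X,NH)$, and let $U\subset\mathbb G_m^d\subset\mathbb P^d$ be a non-empty Zariski open set. Assume that*
$$\operatorname{ht}\big((f_j/z_0^N)(y)\big)\le B$$
*for all $j$ and all $y\in X$ such that $\pi(y)$ is a torsion point of $U$. Then, at every $x\in X$ where the $f_j$ do not all vanish,*
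$$\operatorname{ht}(f_1(x):\dots:f_k(x))\le N\operatorname{ht}(\pi(x))+Ck(B+N).$$
*The constant $C$ depends only on $d$ and $\ell$.*

*Proof.* Let $f$ be one of the $f_j$. Multiplication by $f$ is a map $\pi_*\mathcal O_X\to\pi_*\mathcal O_X\otimes\mathcal O(N)$ of vector bundles of rank $\ell$. Its characteristic polynomial gives a relation
$$f^\ell+a_1(z)f^{\ell-1}+\dots+a_\ell(z)=0, \tag{3.3.1}$$
where $a_i$ is a form of degree $iN$ in $z_0,\dots,z_d$.

For $\zeta\in\mathbb G_m^d$, the number $a_i(1,\zeta)$ is, up to sign, an elementary symmetric function of the values of $f/z_0^N$ on $\pi^{-1}(\zeta)$, counted with multiplicity. If $\zeta$ is a torsion point of $U$, its height is therefore at most $\ell(B+\log2)$. By Lemma 3.1,
$$\operatorname{ht}^+(a_i)\le\ell(B+\log2)+d\ell N\log2.$$

Now choose a trivialization of $H$ at $x$, and work over a sufficiently large number field. The usual bound for the roots of (3.3.1) gives
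$$|f(x)|_v\le\epsilon_v\Big(\prod_{i=1}^{\ell}\max(1,|a_i|_v)\Big)\max_{0\le i\le d}|z_i(x)|_v^N.$$
Here $\epsilon_v=1$ at finite places and $\epsilon_v=2(d+1)^N$ at infinite places. Take the maximum over $f=f_1,\dots,f_k$, take logarithms, and sum over $v$ with the weights $n_v$. ∎

## 4. Heights outside the base locus

We keep the notation of 3.2. Fix an integer $e$ with $1\le e\le d$, and put $c=d-e$. If $c\ge1$, define reduced closed subschemes of $X$ by
$$Y_\tau=\{z_i=\tau_iz_0\ \ (1\le i\le c)\}\quad(\tau\in\mathbb G_m^c),\qquad Z=\{z_0=\dots=z_c=0\}.$$
If $c=0$, put $Y_\tau=Z=X$. In both cases $Z\subset Y_\tau$ and $\dim Y_\tau=e$.

**Theorem 4.1.** *Let $D_1,\dots,D_r$ be divisors on $X$ with fixed Weil heights. There is a constant $C$ with the following property. Let $n\in\mathbb Z^r$, and put*
$$L=\sum n_iD_i,\qquad h_L=\sum n_ih_{D_i},\qquad m=\sum|n_i|.$$
*Assume that*

(i) *$H^0(X,L)\to H^0(Z,L)$ is injective;*

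(ii) *$H^0(X,L)\to H^0(Y_\tau,L)$ is surjective for all $\tau$ in a non-empty Zariski open set $U_0\subset\mathbb G_m^c$.*

*Then $h_L(x)\ge-Cm^{e+1}$ for all $x\notin\operatorname{Bs}|L|$.*

For $e=d$ both assumptions hold trivially, and we obtain Theorem B.

*Proof.* We may assume that $m\ge1$ and that $V=H^0(X,L)$ is non-zero. All constants below are independent of $n$, $\tau$ and $U_0$.

Choose an integer $a\ge1$ such that all the divisors $aH\pm D_i$ are base point free, and such that forms of degree $N$ on $\mathbb P^b$ surject onto $H^0(X,NH)$ for every $N\ge a$. Fix finitely many generating sections for each $aH\pm D_i$. Put $N=am$. Then
$$NH-L=\sum_{n_i\ne0}|n_i|\big(aH-\operatorname{sgn}(n_i)D_i\big).$$
For each $i$ in this sum, take the $|n_i|$-th power of one of the fixed generators, and multiply these powers. The resulting sections $q_1,\dots,q_k$ generate $NH-L$, and $k$ is bounded independently of $n$. Heights add under the Segre map and are multiplied by $|n_i|$ under the $|n_i|$-th power map. Hence
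$$\operatorname{ht}(q_1(x):\dots:q_k(x))=N\operatorname{ht}(\pi(x))-h_L(x)+O(m) \tag{4.1.1}$$
uniformly in $x\in X$.

Let $S\subset X$ be the set of points whose image under $\pi$ can be written with every coordinate zero or a root of unity. The ample height $\operatorname{ht}\circ\pi$ vanishes on $S$. So every fixed Weil height is bounded on $S$, and the left side of (4.1.1) is $O(m)$ there.

If $\tau$ is a torsion point, then $S\cap Y_\tau$ is dense in $Y_\tau$. Indeed, each component of $Y_\tau$ is finite and surjective over the linear space $\pi(Y_\tau)$, and the points of $\pi(S)$ in that linear space are dense. In the same way, $S\cap Z$ is dense in $Z$.

Put $\rho=\dim V$. By (i), there are points $y_1,\dots,y_\rho\in S\cap Z$ at which no non-zero element of $V$ vanishes simultaneously. For each $l$, choose indices $j_l$ and $i_l$ with $q_{j_l}(y_l)\ne0$ and $z_{i_l}(y_l)\ne0$. The linear forms
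$$s\longmapsto\big(sq_{j_l}/z_{i_l}^N\big)(y_l)\qquad(1\le l\le\rho)$$
are a basis of $V^\vee$. Let $s_1,\dots,s_\rho$ be the dual basis of $V$. Finally, let $U\subset\mathbb G_m^d$ be the inverse image of $U_0$ under the projection to the first $c$ coordinates.

**Claim 4.1.2.** *If $\pi(y)$ is a torsion point of $U$, then for all $p$ and $j$,*
$$\operatorname{ht}\big((s_pq_j/z_0^N)(y)\big)\le Cm^{e+1}.$$

The point $y$ lies on $Y=Y_\tau$ for a torsion point $\tau\in U_0$. We take as unknowns the coefficients of $k$ forms $F_1,\dots,F_k$ of degree $N$ on $\mathbb P^b$, and impose the equations
$$F_j(w)q_{j'}(w)=F_{j'}(w)q_j(w)\qquad(w\in S\cap Y,\ \ 1\le j<j'\le k), \tag{a}$$
$$F_{j_l}(y_l)=\delta_{lp}\,z_{i_l}(y_l)^N\qquad(1\le l\le\rho). \tag{b}$$
The system is solvable, since we may take for $F_j$ a form which restricts to $s_pq_j$ on $X$.

Conversely, let $(F_j)$ be any solution. Since $Y$ is reduced and $S\cap Y$ is dense, the equations (a) show that the local sections $F_j/q_j$ glue to a section of $L|_Y$. By (ii), this is the restriction of some $s\in V$. The points $y_l$ lie on $Y$, so (b) gives $s=s_p$. Thus every solution satisfies
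$$F_j|_Y=(s_pq_j)|_Y. \tag{4.1.3}$$

Each non-zero entry of a row of (a) is, up to sign, a monomial of degree $N$ in the coordinates of $w$ multiplied by some $q_j(w)$. Each non-zero entry of a row of (b) is a monomial of degree $N$ in the coordinates of $y_l$. As $w,y_l\in S$, all rows have height $O(m)$.

Next we bound the rank. The equations involve the $F_j$ only through their restrictions to $Y$. The homogeneous coordinate ring of $X$ is generated over $\overline{\mathbb Q}[z_0,\dots,z_d]$ by a fixed finite number $k_0$ of homogeneous elements. On $Y$, the coordinates $z_1,\dots,z_c$ are multiples of $z_0$. So the rank is at most
$$k\,k_0\binom{N+e}{e}=O(m^e).$$

By Lemma 1.2, there is a solution whose coefficient vector $u$ satisfies $\operatorname{ht}(1:u)=O(m^{e+1})$. Since $y\in S$, we get
$$\operatorname{ht}\big((F_j/z_0^N)(y)\big)\le\operatorname{ht}(1:u)+N\operatorname{ht}(z_0(y):\dots:z_b(y))+\log\binom{N+b}{b}=O(m^{e+1}).$$
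Together with (4.1.3), this proves the claim.

Now let $x\notin\operatorname{Bs}|L|$, and choose $p$ with $s_p(x)\ne0$. By the claim, Proposition 3.3 applies to the sections $f_j=s_pq_j$ with $B=Cm^{e+1}$. It gives
$$\operatorname{ht}(q_1(x):\dots:q_k(x))=\operatorname{ht}(f_1(x):\dots:f_k(x))\le N\operatorname{ht}(\pi(x))+O(m^{e+1}).$$
Comparison with (4.1.1) proves the theorem. ∎

## 5. Proof of the main theorem

We first reduce to the case where $X$ is smooth. Let $g:X'\to X$ be a resolution of singularities. If $D$ is nef, then so is $g^*D$, and $\nu(g^*D)\le\nu(D)$ by the projection formula. Moreover,
$$\mathbf B_-(g^*D)\subset g^{-1}\mathbf B_-(D).$$
To see this, let $A'$ be ample on $X'$ with $g^*D+A'$ rational. Choose a small ample $A$ on $X$ such that $D+A$ is rational and $A'-g^*A$ is ample. Then $\mathbf B(g^*D+A')\subset g^{-1}\mathbf B(D+A)$. By Lemma 1.3, the theorem for $X'$ therefore implies the theorem for $X$.

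So assume that $X$ is smooth. By homogeneity we may assume $|t|\le1$. After enlarging the list $D_1,\dots,D_r$, we may also assume that it contains $K_X$ and a very ample divisor $A$. All constants below are independent of $t$, $m$ and $x$.

**5.1 Step 1.** Choose an integer $k$ such that $kA+\sum u_iD_i$ is ample whenever $\max|u_i|\le1$. For an integer $m\ge1$, put
$$M_m=\sum\lfloor mt_i\rfloor D_i+kA,\qquad L_m=K_X+(d+1)A+M_m.$$
The divisor $M_m-mD$ is ample, so $\mathbf B(M_m)\subset\mathbf B_-(D)$. By (1.6.1),
$$\operatorname{Bs}|L_m|\subset\mathbf B_-(D). \tag{5.1.1}$$
With respect to the $D_i$, the coefficients of $L_m$ are $O(m)$, and those of $L_m-mD$ are $O(1)$. Hence
$$h_{L_m}(x)\le m\,h_D(x)+Ch(x). \tag{5.1.2}$$

**5.2 Step 2.** Assume in this step that $D$ is nef and that $\nu=\nu(D)\le d-2$. Put $e=\nu+1$ and $c=d-e$. We check the assumptions of Theorem 4.1 for all the $L_m$.

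Since $L_m-mD$ is bounded, there is one very ample divisor $H$ such that $H-(L_m-mD)$ is ample for all $m$ and $t$. By Bertini's theorem, we can choose the coordinates of 3.2 so that the scheme $\{z_0=\dots=z_i=0\}$ is smooth of codimension $i+1$ in $X$ for $0\le i\le c$. For $\tau\in\mathbb G_m^c$, put
$$X_i=\{z_j=\tau_jz_0\ \ (1\le j\le i)\}\subset X.$$
For $\tau$ in a non-empty Zariski open set, each $X_i$ is smooth of dimension $d-i$. Away from $z_0=0$ this is generic smoothness. Along $z_0=0$ it follows from the choice of coordinates. Thus we have a chain
$$X=X_0\supset X_1\supset\dots\supset X_c=Y_\tau\supset X_{c+1}:=Z,$$
in which each term is a smooth divisor of class $H$ in the preceding one.

We apply Theorem 2.1 on $X_i$ with $P=mD$ and $M=H-L_m$. The sum $M+P$ is ample, and $\nu(P|_{X_i})\le\nu$. Since $\dim X_c=\nu+1$, we obtain
$$H^0(X_i,L_m-H)=0\quad(i\le c),\qquad H^1(X_i,L_m-H)=0\quad(i<c).$$
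Therefore the restriction map $H^0(X_i,L_m)\to H^0(X_{i+1},L_m)$ is bijective for $i<c$ and injective for $i=c$. This proves (i) and (ii) of Theorem 4.1.

**5.3 Step 3.** In the situation of Step 2, take $e=\nu+1$. For part (2) of the theorem, take $e=d$, with any $H$ and $\pi$. In either case, Theorem 4.1 and (5.1.1) give
$$h_{L_m}(x)\ge-Cm^{e+1}\qquad(m\ge1,\ x\notin\mathbf B_-(D)).$$

**5.4 Step 4.** Combining this with (5.1.2), we have
$$h_D(x)\ge-C\Big(m^e+\frac{h(x)}m\Big)\qquad\text{for every }m\ge1.$$
Take $m=\lceil h(x)^{1/(e+1)}\rceil$. Since $h(x)\ge1$, this gives
$$h_D(x)\ge-C'h(x)^{e/(e+1)}.$$
With $e=d$ this is (2). With $e=\nu+1$ it is (1) for $\nu\le d-2$, because $\mathbf B_-(D)$ is empty for nef $D$. If $\nu\ge d-1$, then $d/(d+1)\le(\nu+1)/(\nu+2)$, and (1) follows from (2). ∎

## 6. Canonical heights and the cone of curves

Let $f$ be a surjective endomorphism of a smooth projective variety $X$, and let $\delta$ be the spectral radius of $f^*$ on $N^1(X)_{\mathbb R}$. For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that
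$$h(f^n(x))\le C_\varepsilon(\delta+\varepsilon)^nh(x)$$
for all $n$ and $x$ (cf. [KS], [Ma]). If $f^*D\equiv\lambda D$ with $\lambda>\sqrt\delta$, then the limit
$$\hat h_{D,f}(x)=\lim_{n\to\infty}\lambda^{-n}h_D(f^n(x))$$
exists [KS, Theorem 5]. For nef $D$, inequality (0.1) shows that this limit is non-negative when $h(f^n(x))=O(\lambda^n)$. It gives no conclusion when the height grows faster, for instance like $n\lambda^n$. The main theorem does.

**Corollary 6.1.** *Let $D$ be a nef $\mathbb R$-divisor of numerical dimension $\nu$ with $f^*D\equiv\lambda D$, where $\lambda>\delta^{(\nu+1)/(\nu+2)}$. Then $\hat h_{D,f}\ge0$ on $X(\overline{\mathbb Q})$. If moreover $f^*D\sim_{\mathbb R}\lambda D$, then $h_D$ is bounded below on $X(\overline{\mathbb Q})$.*

*Proof.* Put $\theta=(\nu+1)/(\nu+2)$, and choose $\varepsilon$ with $(\delta+\varepsilon)^\theta<\lambda$. By the main theorem,
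$$\lambda^{-n}h_D(f^n(x))\ge-C\Big(\frac{(\delta+\varepsilon)^\theta}{\lambda}\Big)^nh(x)^\theta,$$
and the right side tends to zero. Under $\mathbb R$-linear equivalence, Tate's telescoping argument gives $h_D=\hat h_{D,f}+O(1)$ (cf. [CS]). ∎

The uniformity in $t$ of the main theorem has a geometric meaning. Let $X$ be any projective variety of dimension $d\geq1$, and let $D_1,\dots,D_r$ be divisors whose classes form a basis of $N^1(X)_{\mathbb R}$. Define the *height class* $\mathbf h(x)\in N_1(X)_{\mathbb R}$ by $D_i\cdot\mathbf h(x)=h_{D_i}(x)$. We give $N_1(X)_{\mathbb R}$ a Euclidean norm.

**Corollary 6.2.** *The distance from $\mathbf h(x)$ to the closed cone of curves $\overline{\operatorname{NE}}(X)$ is $O(h(x)^{d/(d+1)})$.*

*Proof.* The cones $\overline{\operatorname{NE}}(X)$ and $\operatorname{Nef}(X)$ are dual. So the distance is the supremum of $-D\cdot\mathbf h(x)$ over the nef classes $D$ of dual norm at most one. Apply (2) of the main theorem. ∎

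**Example 6.3.** Let $E$ be an elliptic curve with origin $O$, and let $Q\in E$ be a non-torsion point. On $X=E\times\mathbb P^\nu$, let $D$ be the sum of the pull-backs of $(Q)-(O)$ and of a hyperplane. Then $D$ is nef of numerical dimension $\nu$. Let $\hat h$ be the Néron–Tate height of $(O)$. For a fixed $y\in\mathbb P^\nu$, the points $x_n=(nQ,y)$ satisfy $h(x_n)\asymp n^2$ and
$$h_D(x_n)=\hat h((n-1)Q)-\hat h(nQ)+O(1)=-2n\,\hat h(Q)+O(1).$$
So no exponent less than $1/2$ is possible in the main theorem. For $\nu=0$ and $f=[2]$, we have $\lambda=2$, $\delta=4$ and $\hat h_{D,f}(Q)<0$. Hence the strict inequality on $\lambda$ in Corollary 6.1 is necessary when $\nu=0$.
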